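\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theoi}{Theorem}
\newtheorem{coroi}[theoi]{Corollary}

\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\wt}{\widetilde}
\newcommand{\pt}{\mathrm{pt}}
\newenvironment{prv}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}

\begin{document}
\title[Fundamental group of the orbifold of surfaces with simple singularities]{On the fundamental group of the orbifold attached to families of surfaces with simple singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a $5$-jet ample line bundle on a smooth projective threefold, for instance $\mathcal O(d)$ on $\PP^3$ with $d\ge5$, and let $\wt U$ be the orbifold of members of $|L|$ with singularities of type A-D-E. We show that the hyperplane class vanishes on $\pi_2(\wt U)$. Hence Toledo's conjecture holds for every compact K\"ahler manifold with a nonconstant map to $\wt U$. We deduce the conjecture of Eyssidieux and M\'egy: the monodromy representation of $\pi_1(\wt U)$ has infinite kernel for every $d\ge5$. Finally, we show that for these degrees $\pi_1(\wt U)$ is not residually finite.
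\end{abstract}

\maketitle

Following an idea of Carlson and Toledo, Simpson \cite{Si} and M\'egy \cite{Me} constructed projective manifolds that carry unusual variations of Hodge structure. They parametrize complete families of even-dimensional hypersurfaces with simple singularities. Eyssidieux and M\'egy \cite{EM} organized these examples around a single orbifold $\wt U$ and studied its period map. Two problems about fundamental groups stayed open. One is Toledo's conjecture, which asks whether $H^2(\pi_1(Z),\Q)\ne0$ for a compact K\"ahler manifold $Z$ with infinite fundamental group. For these examples it was known only in special cases \cite{Me}. The other is \cite[Conjecture 1]{EM}: for surfaces of degree $d\ge5$ in $\PP^3$, the monodromy representation of $\pi_1(\wt U)$ should have infinite kernel. This paper proves the second conjecture, and proves the first for the examples built from surfaces.

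We first recall the construction. Let $X$ be a smooth connected complex projective threefold. A line bundle $L$ is \emph{$k$-jet ample} if $H^0(X,L)\to\bigoplus_i L\otimes\mathcal O_X/\mathfrak m_{x_i}^{k_i}$ is onto whenever the points $x_i$ are distinct and $\sum k_i\le k+1$. The bundle $\mathcal O_{\PP^3}(d)$ is $d$-jet ample. \emph{Throughout, $L$ is $5$-jet ample.} Write $Y_f$ for the surface defined by a section $f$. Let $U\subset|L|$ be the open set of surfaces with at most A-D-E singularities, and let $U(k)\subset U$ be the open set where the total Tjurina number is at most $k$. The discriminant $D=|L|-U(0)$ is an irreducible hypersurface.

Fix a smooth member $Y$ and put $\Pi=\pi_1(U(0),[Y])$. Let $\Delta\subset H^2(Y,\Z)/\text{torsion}$ be the set of vanishing cycles and $V$ the lattice that it spans. Let $\rho:\Pi\to O(V)$ be the monodromy representation and $\Gamma$ its image. A torsion-free normal subgroup of finite index in $\Gamma$, with quotient $G$, defines a Galois cover of $U(0)$. This cover extends to a finite cover $U'\to U$ with $U'$ normal. The orbifold of \cite{EM} is the stack $\wt U=[U'/G]$, and $\rho$ descends to
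\[\bar\rho:\pi_1(\wt U)\longrightarrow\Gamma .\]
The examples of Simpson and M\'egy are the preimages in $U'$ of general linear subspaces of $|L|$ of small dimension. Let $h\in H^2(\wt U,\Q)$ be the pullback of the hyperplane class of $|L|$. Our main result says that $\wt U$ is symplectically aspherical.

\begin{theoi}\label{main}
The class $h$ vanishes on $\pi_2(\wt U)$. It is therefore the image of a nonzero class in $H^2(\pi_1(\wt U),\Q)$.
\end{theoi}

\begin{coroi}\label{toledo}
Let $Z$ be a compact connected K\"ahler manifold and $g:Z\to\wt U$ a morphism whose image in $U$ has dimension $k\ge1$. Then $H^{2j}(\pi_1(Z),\Q)\neq0$ for $1\le j\le k$. In particular $Z$ satisfies Toledo's conjecture. If $g$ is finite, then $Z$ has large fundamental group.
\end{coroi}

The class of Theorem \ref{main} cannot come from the arithmetic group $\Gamma$, which has no second rational cohomology. This gives the conjecture of \cite{EM}, on any threefold.

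\begin{theoi}\label{kernel}
The kernel of $\bar\rho$ is infinite. More precisely, $H^1(\ker\bar\rho,\Q)$ and $H^2(\ker\bar\rho,\Q)$ are not both zero. This holds in particular for $X=\PP^3$ and $L=\mathcal O(d)$, for every $d\ge5$.
\end{theoi}

A refinement of Theorem \ref{main} shows that no other linear representation is faithful either.

\begin{theoi}\label{nonrf}
Suppose that $(X,L)=(\PP^3,\mathcal O(d))$ with $d\ge5$, or that $L$ is $9$-jet ample. Then $\pi_1(\wt U)$ is not residually finite, hence not linear. The same holds for the fundamental group of Simpson's surface, the preimage in $U'$ of a general plane of $|L|$.
\end{theoi}

Carlson and Toledo \cite{CT} proved that $\ker\rho$ is large, by means of a second linear representation of $\Pi$. As noted in \cite{EM}, their method does not apply to $\bar\rho$. A local analogue of Theorem \ref{kernel}, for Milnor fibres, is treated by gauge theory in \cite{KLMM}. That paper leaves closed manifolds aside, and we do not use it.

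Our proof is symplectic. A sphere in $\wt U$ gives a non-holomorphic family of surfaces with finitely many nodal members. We choose small resolutions so that it becomes a Hamiltonian fibration over $S^2$. A theorem of Seidel \cite{Se1} provides pseudo-holomorphic sections through every point, and associativity of the quantum product then forces the degree of the sphere to be zero. The use of small resolutions to undo squared Dehn twists comes from Atiyah, Kronheimer and Seidel \cite{At,Kr,Se2}; see also \cite{STY}. Counting $(-2)$-curves in families is an idea of Kronheimer \cite{Kr}, used for K3 surfaces by Smirnov \cite{Sm}. The computation of Section \ref{s3} follows a method of McDuff \cite{Mc1,Mc2}, who obtained closely related vanishing results for Hamiltonian loops. Theorem \ref{nonrf} relies on Deligne's central extensions \cite{De2}. The first projective groups that are not residually finite are due to Toledo \cite{To}, and central extensions of arithmetic groups were used for that purpose by him and by Catanese, Koll\'ar and Nori.

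The small resolutions that we need exist only for families of surfaces. We prove nothing about hypersurfaces of dimension $4$ or more.

\section{The orbifold $\wt U$ and reduction to nodal surfaces}

We collect some consequences of jet ampleness (\ref{11}), and then show that only surfaces with one node matter for $\pi_1$ and $\pi_2$ (\ref{12}).

\subsection{Consequences of jet ampleness}\label{11}

\begin{lem}\label{jets}
\begin{enumerate}[(a)]
\item The bundle $K_X+L$ is ample.
\item The set $|L|-U(2)$ has codimension at least $3$. At each point of $U(2)$, the system $|L|$ induces a versal deformation of the singularities.
\item The lattice $V$ has signature $(r,s)$ with $r\ge8$ and $s\ge44$, and $\Gamma$ has finite index in $O(V)$.
\end{enumerate}
\end{lem}

\begin{prv}
(a) On any irreducible curve, some section of $L$ vanishes to order exactly $5$ at a smooth point. So $L$ has degree at least $5$ on every curve. By the cone theorem, each $K_X$-negative extremal ray contains a curve $C$ with $-K_X\cdot C\le4$. Hence $K_X+\frac45L$ is nef and $K_X+L$ is ample.

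(b) A member outside $U(2)$ has three singular points, or two of which one is not a node, or one that is neither $A_1$ nor $A_2$. At fixed points these are conditions on jets with $(k_i)=(2,2,2)$, $(3,2)$ and $(4)$. They have codimension $12$, $9$ and $6$, while the points move in dimension $9$, $6$ and $3$. Versality holds because subschemes of length at most $2$ impose independent conditions on $|L|$.

(c) The form on $V$ is nondegenerate by the hard Lefschetz theorem, and $\Delta$ is one orbit of $\Gamma$. Some section has $5$-jet $x^5+y^5+z^5$ at a point. Its Milnor lattice maps to $V$, preserving the form, and has $8$ positive and $44$ negative directions. In the same way $(V,\Delta)$ contains the vanishing lattice of $x^3+y^3+z^4$. By Ebeling's theorem \cite{Eb}, in the form used by Beauville \cite{Be}, the reflection group of a nondegenerate vanishing lattice containing this one has finite index in the orthogonal group.
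\end{prv}

\subsection{The first two homotopy groups}\label{12}

Let $U'(k)$ be the preimage of $U(k)$ in $U'$. A \emph{meridian} is an element $\sigma\in\Pi$ that follows a path to a smooth point of $D$, turns once around $D$ positively and returns. It determines a pair $\pm\delta(\sigma)\subset\Delta$, and $\rho(\sigma)$ is the reflection in $\delta(\sigma)$. Let $N\subset\Pi$ be the normal subgroup generated by the squares of meridians.

\begin{prop}\label{reduction}
The variety $U'(2)$ is smooth, $\pi_1(\wt U)=\Pi/N$, and the map $\pi_2(U'(1))\to\pi_2(U')=\pi_2(\wt U)$ is onto.
\end{prop}

\begin{prv}
Let $\mathcal B\subset U$ be a small ball centred at $[f]$. The base of the miniversal deformation of the singularities of $Y_f$ is $\mathfrak h/W$, where $W$ is the product of their Weyl groups, acting on its reflection representation $\mathfrak h$. There is a classifying map $\mathcal B\to\mathfrak h/W$. Put $\mathcal B'=\mathcal B\times_{\mathfrak h/W}\mathfrak h$. It is finite over $\mathcal B$ and is cut out of $\mathcal B\times\mathfrak h$ by $\dim\mathfrak h$ equations, so it is a local complete intersection. It is smooth over $U(2)$ by versality. By Lemma \ref{jets}(b) and Serre's criterion, it is normal.

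The Milnor lattices of simple singularities are definite, so $W$ embeds in $O(V)$. The local monodromy group therefore has the same image in $W$ and in $\Gamma$. Being finite, this image embeds in $G$. So the components of $\mathcal B'$ and those of the preimage of $\mathcal B$ in $U'$ are the same cover of $\mathcal B$. Thus $U'$ is a local complete intersection and $U'(2)$ is smooth.

Take a Whitney stratification of $U'$ in which $U'(2)$ is a stratum, and remove the other strata in order of increasing dimension. A stratum of codimension $c\ge3$ has a neighbourhood that is a bundle of cones over the link of a $c$-dimensional local complete intersection. Such a link is $(c-2)$-connected \cite{Ha}. Hence the pair $(U',U'(2))$ is $2$-connected. So is $(U'(2),U'(1))$, by general position.

This proves the assertion on $\pi_2$, and shows that $\pi_1(\wt U)=\pi_1([U'(1)/G])$. The latter orbifold is $U(1)$ with isotropy of order $2$ along $D$, so its fundamental group is $\Pi/N$.
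\end{prv}

\begin{coro}\label{simpson}
The preimage $\Sigma\subset U'$ of a general plane of $|L|$ is a smooth projective surface, and $\pi_1(\Sigma)$ is a subgroup of finite index of $\pi_1(\wt U)$.
\end{coro}

\begin{prv}
The plane lies in $U(2)$, so $\Sigma$ is projective, and it is smooth by Bertini's theorem. By Zariski's theorem the complement of $D$ in the plane has fundamental group $\Pi$. As above, $\pi_1([\Sigma/G])=\Pi/N$.
\end{prv}

\section{Symplectic interpretation of a sphere in $\wt U$}\label{s2}

By a \emph{minimal fibration} we mean a smooth fibre bundle $\pi:P\to S^2$, with a smooth family of complex structures $J_b$ on its fibres, such that:
\begin{enumerate}[(i)]
\item each fibre is a connected projective surface with nef canonical bundle;
\item some closed $2$-form $\omega$ on $P$ tames every $J_b$, that is, $\omega(v,J_bv)>0$ for each nonzero vertical vector $v$.
\end{enumerate}
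The dependence on $b$ need not be holomorphic. We write $F\in H^2(P)$ for the pullback of the positive generator of $H^2(S^2,\Z)$, and $K\in H^2(P)$ for the first Chern class of the fibrewise canonical bundle. In this section we attach a fibration to a sphere in $U'(1)$ (\ref{21}) and check that it is minimal (\ref{22}).

\subsection{Choice of small resolutions}\label{21}

Let $D'\subset U'(1)$ be the reduced preimage of $D$, a smooth divisor. Let $u:S^2\to U'(1)$ be a smooth based map transverse to $D'$. It meets $D'$ at points $b_1,\dots,b_m$, with signs $\epsilon_1,\dots,\epsilon_m$.

Pull the universal surface back to $U'(1)$. Near the node of the fibre over a point of $D'$, it has equation $x^2+y^2+z^2=t^2$, where $t$ is a local equation of $D'$. Over a neighbourhood of that point it has two small resolutions. Each is a smooth proper family, whose fibres over $D'$ are the minimal resolutions of the nodal surfaces. The class of the exceptional curve is a vanishing cycle, and it has opposite signs in the two families \cite{At}.

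The monodromy around $b_i$ is the square of a reflection. So the groups $H^2$ of the fibres over $S^2-\{b_1,\dots,b_m\}$ form a constant local system, which we identify with $H^2(Y)$. Each $b_i$ then determines a pair $\pm\delta_i\subset\Delta$. Choose $\eta\in H^2(Y,\R)$ orthogonal to none of the $\delta_i$, and fix their signs by
\[\eta\cdot\delta_i>0 .\]
Near $u(b_i)$ take the small resolution whose exceptional curve has class $\delta_i$. Pulling back by $u$, we obtain a smooth bundle $\pi:P\to S^2$ of complex surfaces, and a smooth map $\phi:P\to X$ that is holomorphic on each fibre. Let $E_i$ be the exceptional curve in the fibre over $b_i$.

\subsection{Construction of the taming form}\label{22}

\begin{lem}\label{wang}
The restriction $H^2(P,\R)\to H^2(Y,\R)$ is onto.
\end{lem}

\begin{prv}
This is Blanchard's argument. In the Wang sequence, the image of $H^*(P)$ in $H^*(Y)$ is the kernel of a derivation $\theta$ of degree $-1$. Classes coming from $X$ extend to $P$. By the Lefschetz theorems these include all of $H^1(Y)$, $H^3(Y)=L\cdot H^1(Y)$ and $H^4(Y)$. For $a\in H^2(Y)$ and $c\in H^3(Y)$ we get $0=\theta(ac)=\theta(a)c$. So $\theta(a)=0$ by Poincar\'e duality.
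\end{prv}

\begin{prop}\label{fibration}
The bundle $P$ is a minimal fibration. If $e=\langle h,u\rangle$ and $A=K_X+L$, then
\[\int_PK^3=e\,(A^3+3A^2L).\]
\end{prop}

\begin{prv}
The canonical bundle of each fibre is $\phi^*A$, which is nef by Lemma \ref{jets}(a).

By Lemma \ref{wang}, there is a closed $2$-form $\alpha$ on $P$ whose class on the fibres is $\eta$. The spheres $E_i$ are disjoint and $\int_{E_i}\alpha>0$. After adding an exact form, we may assume that $\alpha$ is a positive area form on each $E_i$. Let $\omega_X$ be a K\"ahler form on $X$. On the compact bundle of unit vertical vectors, the function $\phi^*\omega_X(v,J_bv)$ is nonnegative and vanishes only where $d\phi(v)=0$. Near $E_i$, the resolution of the node is given in a chart by $(s,w)\mapsto(s,sw,sw^2)$. So $d\phi(v)=0$ only for $v$ tangent to some $E_i$, and there $\alpha(v,J_bv)>0$. By compactness, $\omega=\phi^*\omega_X+\varepsilon\alpha$ tames every $J_b$ for small $\varepsilon>0$.

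The universal surface is a divisor of type $\mathcal O(1)\boxtimes L$ in $|L|\times X$, and small resolutions are crepant. By adjunction $K=\phi^*A+eF$. The image of $[P]$ in $S^2\times X$ is dual to $L+eF$. Thus $\int_PK^3=(A+eF)^3(L+eF)$, which is the stated number.
\end{prv}

\section{A Gromov--Witten identity for minimal fibrations}\label{s3}

In this section $P$ is any minimal fibration. We recall the facts that we need (\ref{31}), apply Seidel's theorem (\ref{32}), and derive the identity (\ref{33}).

\subsection{Invariants in vertical classes}\label{31}

Extend the $J_b$ to an almost complex structure $J$ on $P$, by lifting the complex structure of $S^2$ to the $\omega$-orthogonal complement of the fibres. Then $\pi$ is $J$-holomorphic. Adding to $\omega$ the pullback of a large area form gives a symplectic form $\Omega$ that tames $J$.

For $B\in H_2(P,\Z)/\text{torsion}$ and classes $a_i\in H^{\mathrm{even}}(P,\C)$, let $\langle a_1,\dots,a_k\rangle_B$ be the genus zero Gromov--Witten invariant of $(P,\Omega)$. We use its standard properties \cite{FO,MS}.
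\begin{itemize}
\item It vanishes unless $B$ is represented by a $J$-holomorphic stable map and $\sum\deg a_i=2c_1(P)\cdot B+2k$.
\item We have $\langle a,b,c\rangle_0=\int_Pabc$.
\item For $B\ne0$, inserting the class $1$ gives zero, and inserting a class $a$ of degree $2$ multiplies the invariant by $a\cdot B$.
\item The WDVV (associativity) relations hold.
\end{itemize}
Let $\Lambda$ be the Novikov ring of formal sums $\sum c_Bq^B$, with $c_B\in\C$, that have finitely many terms below each bound on $\Omega\cdot B$. It is an integral domain.

If $B$ is represented by a stable map, then $F\cdot B\ge0$, with equality exactly when the map lies in one fibre. We call $B$ \emph{vertical} if $F\cdot B=0$.

\begin{lem}\label{vertical}
Let $B\neq0$ be vertical and suppose that $\langle a,b,c\rangle_B\ne0$, with $a,b,c$ homogeneous. Then $K\cdot B=0$, and $a,b,c$ have degree $2$.
\end{lem}

\begin{prv}
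The class $B$ is that of a holomorphic curve in a fibre, so $c_1(P)\cdot B=-K\cdot B\le0$. The three degrees are at least $2$, and their sum is $6-2K\cdot B$.
\end{prv}

Define a $\Lambda$-bilinear product $\circ$ on $H^{\mathrm{even}}(P,\C)\otimes\Lambda$ by
\[\int_P(a\circ b)\,c=\sum_{B\text{ vertical}}\langle a,b,c\rangle_B\,q^B .\]
By Lemma \ref{vertical}, $a\circ b=ab$ as soon as one factor is $F$, is $K$, or has degree different from $2$. If $a$ and $b$ have degree $2$, then $a\circ b$ has degree $4$ and $(a\circ b)F=abF$.

\subsection{Sections through a point}\label{32}

Put
\[[a_1,\dots,a_k]=\sum_{F\cdot B=1}\langle a_1,\dots,a_k\rangle_B\,q^B,\]
extended $\Lambda$-linearly. Inserting $F$ does not change this series. Let $S=[\pt]$, where $\pt\in H^6(P)$ is the class of a point.

\begin{lem}\label{seidel}
The series $S$ is not zero, and $K\cdot B=0$ for each $B$ that occurs in it.
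\end{lem}

\begin{prv}
The closed form $\omega$ is nondegenerate on the fibres. So $P$ is the Hamiltonian fibration attached to a loop of Hamiltonian diffeomorphisms of a fibre $P_b$. Counting holomorphic sections with one marked point in $P_b$ defines the Seidel element of the quantum homology of $P_b$. This element is invertible (\cite{Se1}; see also \cite{LMP,Mc1}). Its coefficient on the unit $[P_b]$ counts sections through a point, and is obtained from $S$ by specializing the monomials $q^B$.

The moduli space of spheres of class $B\neq0$ in the four-manifold $P_b$ has virtual dimension $-2K\cdot B-2$. This is negative for every class represented by a $J_b$-curve. So the quantum product of $P_b$ is the intersection product, and an invertible element has a nonzero coefficient on $[P_b]$. Hence $S\ne0$. Finally, $\langle\pt\rangle_B\neq0$ forces $c_1(P)\cdot B=2$, and $c_1(P)=2F-K$.
\end{prv}

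\subsection{The identity}\label{33}

For $a\in H^2(P,\C)$ put
\[Q(a)=\int_Pa^2F,\qquad \Phi(a)=\int_P(a\circ a)\,a=\sum_{B\text{ vertical}}\langle a,a,a\rangle_B\,q^B,\]
and let $\partial_a$ be the operator $q^B\mapsto(a\cdot B)q^B$ on $\Lambda$.

\begin{prop}\label{identity}
We have $\Phi(a)\,S=3\,Q(a)\,\partial_aS$.
\end{prop}

\begin{prv}
If a sum of two effective classes has degree $1$ on $F$, exactly one of them is vertical. The WDVV relations in these classes therefore read
\[[a_1\circ a_2,a_3,a_4]+[a_1,a_2,a_3\circ a_4]=[a_1\circ a_3,a_2,a_4]+[a_1,a_3,a_2\circ a_4].\]
We apply them three times, using $F^2=0$ and $(a\circ a)F=a^2F=Q(a)\,\pt$. The quadruple $(a,aF,F,F)$ gives
\[Q(a)\,S=[aF,aF].\]
The quadruple $(a,a,aF,F)$ gives
\[[a\circ a,aF]=[a^2F,a]+[a,aF,aF]=2\,Q(a)\,\partial_aS.\]
The quadruple $(a,a\circ a,F,F)$ gives
\[\Phi(a)\,S=[aF,a\circ a]+[a,a^2F]=3\,Q(a)\,\partial_aS,\]
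as required.
\end{prv}

\begin{coro}\label{vanish}
For every minimal fibration:
\begin{enumerate}[(a)]
\item $\int_PK^3=0$;
\item if $Q(a)=0$, then $\langle a,a,a\rangle_B=0$ for every vertical class $B$.
\end{enumerate}
\end{coro}

\begin{prv}
By Lemma \ref{seidel}, $S$ is not a zero divisor and $\partial_KS=0$. So $\Phi(K)=0$, and $\Phi(K)=\int_PK^3$. Likewise $Q(a)=0$ implies $\Phi(a)=0$.
\end{prv}

\section{The vanishing theorem and relations among squares of meridians}

Corollary \ref{vanish}(a) gives the main theorem (\ref{41}). Part (b) refines it, one vanishing cycle at a time (\ref{42}). The refinement is needed only for Theorem \ref{nonrf}.

\subsection{Proof of Theorem \ref{main}}\label{41}

By Proposition \ref{reduction}, every element of $\pi_2(\wt U)$ is represented by a map $u:S^2\to U'(1)$, which we may take smooth and transverse to $D'$. Proposition \ref{fibration} and Corollary \ref{vanish}(a) give
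\[\langle h,u\rangle\,(A^3+3A^2L)=0 .\]
Since $A$ and $L$ are ample, $\langle h,u\rangle=0$. The class $h$ is not zero, because $U$ contains a line. We conclude by Hopf's exact sequence
\[0\to H^2(\pi_1(\wt U),\Q)\to H^2(\wt U,\Q)\to\mathrm{Hom}(\pi_2(\wt U),\Q).\]
This proves the theorem.\qed

\subsection{Counting squares of meridians}\label{42}

\begin{prop}\label{count}
With the notation of \ref{21}, for every $\delta\in\Delta$ we have
\[\sum_{i\,:\,\delta_i=\pm\delta}\epsilon_i=0 .\]
\end{prop}

\begin{prv}
We may assume that $\delta$ is one of the $\delta_i$. Then no $\delta_i$ equals $-\delta$, by our choice of signs. Let $B$ be the image of $\delta$ in $H_2(P,\Z)/\text{torsion}$. It is vertical and $\phi^*L\cdot B=0$. So a stable map of class $B$ lies in a fibre and is contracted by $\phi$. It is therefore a cover of some $E_i$, say of degree $k$. By Lemma \ref{wang}, $H_2(Y,\Q)$ injects into $H_2(P,\Q)$, so $k\delta_i=\delta$. Comparing squares gives $k=1$. The moduli space thus consists of the embedded spheres $E_i$ with $\delta_i=\delta$.

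We claim that $E_i$ is regular and counts with sign $\epsilon_i$. Its normal bundle in $P$ is an extension of the trivial bundle with fibre $T_{b_i}S^2$ by $\mathcal O(-2)$. The normal Cauchy--Riemann operator respects this extension and is the standard one on both pieces. So its kernel and cokernel are those of the real linear connecting map
\[T_{b_i}S^2\longrightarrow H^1(E_i,\mathcal O(-2))\cong\C .\]
When this map is invertible, the sign of $E_i$ is the sign of its determinant for the complex orientations. The connecting map is the first order obstruction to deforming $E_i$ with the fibre. Hence it is the composite of $du:T_{b_i}S^2\to TU'/TD'$ with the obstruction map of the holomorphic small resolution. The latter is complex linear. It is nonzero because the exceptional curve of a small resolution of $x^2+y^2+z^2=t^2$ has normal bundle $\mathcal O(-1)^2$. This proves the claim.

It follows that $\langle a,a,a\rangle_B=(a\cdot B)^3\sum_{\delta_i=\delta}\epsilon_i$. By Lemma \ref{wang}, we can choose $a$ restricting to $\delta+\lambda L$ on $Y$, where $\lambda^2L^3=2$. Then $Q(a)=0$ and $a\cdot B=-2$. Corollary \ref{vanish}(b) now gives the result.
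\end{prv}

\begin{coro}\label{nu}
There is a homomorphism
\[\nu:N\longrightarrow\bigoplus_{\Delta/\pm1}\Z\]
that sends the square of each meridian $\sigma$ to the basis element $\pm\delta(\sigma)$. It satisfies $\nu(\gamma n\gamma^{-1})=\rho(\gamma)\nu(n)$ for $\gamma\in\Pi$ and $n\in N$.
\end{coro}

\begin{prv}
A relation $\sigma_1^{2\epsilon_1}\cdots\sigma_m^{2\epsilon_m}=1$, with $\epsilon_i=\pm1$, gives a map from a sphere with $m$ holes to $U(0)$. It has trivial monodromy, so it lifts to $U'(0)$. Each boundary circle bounds a small disc that meets $D'$ once, transversally, with sign $\epsilon_i$. We obtain a sphere as in \ref{21}, with $\delta_i=\pm\delta(\sigma_i)$. Proposition \ref{count} shows that $\nu$ is well defined. Equivariance holds on generators.
\end{prv}

\section{Application to the conjectures of Toledo and of Eyssidieux--M\'egy}

\subsection{Proof of Corollary \ref{toledo}}

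By Theorem \ref{main}, $g^*h$ is the image of a class $\xi\in H^2(\pi_1(Z),\Q)$. Let $\omega_Z$ be a K\"ahler form. For $j\le k$ we have $\int_Z(g^*h)^j\,\omega_Z^{\dim Z-j}>0$, so $\xi^j\ne0$.

Suppose that $g$ is finite. Let $Z_1$ be a resolution of an irreducible subvariety of $Z$ of positive dimension. The pullback of $\xi$ to $Z_1$ is nonzero. Finite groups have no rational cohomology in positive degree, so the image of $\pi_1(Z_1)$ in $\pi_1(Z)$ is infinite. Thus $Z$ has large fundamental group.\qed

\subsection{Proof of Theorem \ref{kernel}}

By Lemma \ref{jets}(c), a subgroup $\Gamma_1$ of finite index in $\Gamma$ is a lattice in $H=SO(r,s)^\circ$, with $r,s\ge8$. For a lattice in a connected noncompact simple Lie group $H$ with finite centre, the restriction $H^i_{\mathrm{cont}}(H,\C)\to H^i(\Gamma_1,\C)$ is an isomorphism when $i$ is less than the real rank. This is Borel's theorem \cite{Bo}, with the range given in \cite[Theorem C]{BS}. The symmetric space of $H$ is irreducible and not Hermitian, so it has no invariant $2$-form and $H^2_{\mathrm{cont}}(H,\C)=0$. By transfer, $H^2(\Gamma,\Q)=0$.

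If $H^1(\ker\bar\rho,\Q)$ and $H^2(\ker\bar\rho,\Q)$ both vanished, the Hochschild--Serre spectral sequence would give $H^2(\pi_1(\wt U),\Q)=H^2(\Gamma,\Q)=0$. This contradicts Theorem \ref{main}. In particular $\ker\bar\rho$ is infinite.\qed

\section{Application to residual finiteness}

We assume the hypotheses of Theorem \ref{nonrf}. A singularity of type $Q_{10}$ provides an element of $\pi_1(\wt U)$ that dies in every finite quotient (\ref{61}, \ref{62}). It has a large centralizer (\ref{63}), and Corollary \ref{nu} then shows that it is not trivial (\ref{64}).

\subsection{The singularity $Q_{10}$ and Deligne's extension}\label{61}

The polynomial $f_0=x^2z+y^3+z^4$ is homogeneous of degree $24$ for the weights $9,8,6$. Its Milnor algebra has the basis $\{1,x,z,z^2,z^3\}\cdot\{1,y\}$, so its Milnor number is $10$. Nine of these monomials, $m_1=1,m_2,\dots,m_9$, have weight $w_i<24$. Put $F_t=f_0+\sum t_im_i$ for $t\in T=\C^9$, and let $T^\circ\subset T$ be the set where $\{F_t=0\}$ is smooth.

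The Milnor lattice is $M=\mathrm{II}_{2,2}\oplus E_6(-1)$, of signature $(2,8)$. Let $\mathcal C$ be a component of the cone $\{v\in M_\C: v\cdot v=0,\ v\cdot\bar v>0\}$. It is a $\C^*$-bundle over a bounded symmetric domain, so $\pi_1(\mathcal C)=\Z$. Let $\Gamma_0$ be the arithmetic group of isometries of $M$ that preserve $\mathcal C$ and act trivially on $M^*/M$. Let $\mathcal C^\circ$ be the complement in $\mathcal C$ of the hyperplanes orthogonal to $(-2)$-vectors.

We use the following theorem of Brieskorn and Looijenga \cite{Br,Lo}. \emph{The monodromy group of the family $F_t$ is $\Gamma_0$. It acts freely on $\mathcal C^\circ$, and the periods of $dx\wedge dy\wedge dz/dF_t$ define an isomorphism $T^\circ\cong\Gamma_0\backslash\mathcal C^\circ$. Small loops around the deleted hyperplanes correspond to squares of meridians of the discriminant.} For some other triangle singularities, further hyperplanes must be deleted. This does not happen for $Q_{10}$; compare \cite{WW}, where the ring of modular forms of $\Gamma_0$ is shown to be free, with generators of the weights $24-w_i$.

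The quotient of $\pi_1(T^\circ)$ by the squares of meridians is therefore the orbifold fundamental group $\wt\Gamma_0$ of $[\Gamma_0\backslash\mathcal C]$. It is a central extension
\[1\to\pi_1(\mathcal C)\to\wt\Gamma_0\to\Gamma_0\to1 .\]
Let $c_0\in\pi_1(T^\circ)$ be the loop $f_0-e^{i\theta}$, $0\le\theta\le2\pi$. Then $c_0^{24}$ is an orbit of the weighted circle action on $T^\circ$, so it is central in $\pi_1(T^\circ)$. The periods have weight $9+8+6-24=-1$ for this action. Hence $c_0^{24}$ maps to a generator of $\pi_1(\mathcal C)$.

\begin{lem}\label{deligne}
The image of $c_0^{48}$ lies in every subgroup of finite index of $\wt\Gamma_0$.
\end{lem}

\begin{prv}
The exterior square makes $Sp_4(\Z)$ act on $\mathrm{II}_{2,2}\oplus\langle-2\rangle\subset M$, trivially on the discriminant group. Extending by the identity on the orthogonal complement gives a homomorphism $Sp_4(\Z)\to\Gamma_0$, and an action of $Sp_4(\R)$ on $\mathcal C$. The maximal compact subgroup $U(2)$ preserves a line of $\mathcal C$ and acts on it by $\det^{\pm1}$. So an orbit map induces an isomorphism $\pi_1(Sp_4(\R))\to\pi_1(\mathcal C)$. The pullback of $\wt\Gamma_0$ to $Sp_4(\Z)$ is thus the preimage of $Sp_4(\Z)$ in the universal cover of $Sp_4(\R)$. By Deligne's theorem \cite{De2}, every subgroup of finite index of this preimage contains $2\pi_1(Sp_4(\R))$.
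\end{prv}

\subsection{Passage to the linear system}\label{62}

Fix a point $p\in X$ and local coordinates $x,y,z$ at $p$. Trivialize $L$ near $p$ by a global section $g_1$. On $\PP^3$, with coordinates $(w:x:y:z)$, we take $p=(1:0:0:0)$ and $g_1=w^d$. Let $\A\subset H^0(X,L)$ be the affine space of sections whose Taylor series at $p$ is $f_0$ plus monomials of weight greater than $24$. This is a condition on the $4$-jet, since monomials of degree at least $5$ have weight at least $30$. All these sections have Milnor number $10$ at $p$. Let $\A^\circ\subset\A$ be the open set where $p$ is the only singular point.

\begin{lem}\label{stratum}
The set $\A-\A^\circ$ is a proper irreducible subvariety of $\A$. If it is a hypersurface, its general member has exactly one singular point other than $p$, and that point is a node.
\end{lem}

\begin{prv}
Let $\vec\A$ be the direction of $\A$. We claim that:
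\begin{enumerate}[(i)]
\item $\vec\A$ has no base point other than $p$, and defines a birational map onto its image;
\item $\vec\A$ generates $1$-jets on a dense open set $X_0\subset X-\{p\}$, and no member of $\A$ is singular outside $X_0\cup\{p\}$.
\end{enumerate}
If $L$ is $6$-jet ample, this is clear with $X_0=X-\{p\}$. There remains the case of quintics in $\PP^3$. Then $\vec\A$ contains $z^5$, and it contains $x^4\ell$ and $y^4\ell$ for every linear form $\ell$. Take for $X_0$ the complement of the line $x=y=0$. On that line a member of $\A$ restricts to $z^4(w+\lambda z)$, whose only multiple zero is $p$. This proves the claim.

By (ii), the pairs $(f,x')\in\A\times(X-\{p\})$ with $Y_f$ singular at $x'$ form an affine bundle over $X_0$, of dimension $\dim\A-1$. This gives the first assertion. The second follows from (i) and the biduality theorem, applied to the image of $X$ under the linear system spanned by $\A$.
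\end{prv}

Fix $f\in\A^\circ$, and sections $g_2,\dots,g_9$ with $4$-jets $m_2,\dots,m_9$. For $t\in T$ and $\varepsilon>0$ consider
\[f+\sum_i\varepsilon^{24-w_i}\,t_i\,g_i .\]
Substitute $(\varepsilon^9x,\varepsilon^8y,\varepsilon^6z)$ for $(x,y,z)$ and divide by $\varepsilon^{24}$. The resulting function tends to $F_t$, uniformly on compact sets, as $\varepsilon\to0$. Now $F_t$ has ten critical points, counted with multiplicity. So they account for all the critical points in a Milnor ball of $f$. Hence the surface is smooth when $t$ lies in a given compact subset of $T^\circ$ and $\varepsilon$ is small.

This defines a homomorphism $j:\pi_1(T^\circ)\to\Pi$ that sends meridians to meridians. It induces $\wt\Gamma_0\to\Pi/N$. We have an orthogonal decomposition $V_\Q=M_\Q\oplus M^\perp$. The representation $\rho\circ j$ acts through $\Gamma_0$ on $M_\Q$ and trivially on $M^\perp$. Put $c=j(c_0)$. It is the loop $f-\varepsilon^{24}e^{i\theta}g_1$, a product of ten meridians.

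\subsection{The centralizer of $c^{24}$}\label{63}

Let $f_s$ be a loop in $\A^\circ$ based at $f$. The Milnor number at $p$ is constant along it. So $f_s-\lambda g_1$ defines a smooth surface for all $s$ and all small $\lambda\ne0$. The loop $f_s-\varepsilon^{24}g_1$ therefore commutes with $c$ in $\Pi$. Let $C\subset\Pi$ be the group of these loops. It preserves $M_\Q$ and $M^\perp$.

\begin{lem}\label{invariants}
The group $C$ fixes no nonzero vector of $M^\perp$.
\end{lem}

\begin{prv}
Let $v\in M^\perp$ be fixed. It restricts to zero on the Milnor fibre, so it lies in the subspace $H^2(Y_f,\Q)$ of $H^2(Y,\Q)$. Let $\mathcal Y\subset\A\times X$ be the total space of the family, and put $\mathcal Y^*=\mathcal Y-(\A\times\{p\})$. By (i) above, $\mathcal Y^*$ is an affine bundle over $X-\{p\}$. Choose a resolution of $\mathcal Y$ that is an isomorphism over $\mathcal Y^*$. Over a dense open subset of $\A^\circ$, which we may assume contains $f$, it is a smooth projective family.

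By the global invariant cycle theorem \cite[4.1.1]{De1}, the pullback of $v$ extends to a smooth compactification of this resolution. So $v|_{Y_f-\{p\}}$ comes from
\[H^2(\mathcal Y^*,\Q)=H^2(X-\{p\},\Q)=H^2(X,\Q).\]
Since $M$ is nondegenerate, the link of $p$ is a rational homology sphere, and $H^2(Y_f,\Q)$ injects into $H^2(Y_f-\{p\},\Q)$. Thus $v$ comes from $X$. As $v\in V_\Q$, it is zero.
\end{prv}

\begin{prop}\label{orbits}
Every nonzero vector of $V_\Q$ has an infinite orbit under the centralizer of $c^{24}$ in $\Pi$.
\end{prop}

\begin{prv}
The centralizer contains $C$ and the image of $j$. The arithmetic group $\Gamma_0$ has no nonzero finite orbit in $M_\Q$, by Borel density. It remains to show that $C$ has no nonzero finite orbit in $M^\perp$.

By Lemma \ref{jets}(c), $M^\perp$ is nonzero and indefinite. By Lemma \ref{invariants}, $\A^\circ$ is not simply connected, so $\A-\A^\circ$ is a hypersurface. By Lemma \ref{stratum}, $\rho(C)$ is generated by the reflections in a set of vanishing cycles of $M^\perp$, which form one $C$-orbit up to sign. These cycles span $M^\perp$, again by Lemma \ref{invariants}. A nonzero invariant subspace of $M^\perp\otimes\C$ is then not orthogonal to one of them. So it contains that cycle, and hence all of them. Thus $M^\perp$ is absolutely irreducible.

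A nonzero finite orbit would span $M^\perp$, so $C$ would act through a finite group and preserve a definite form. By Schur's lemma this form would be proportional to the intersection form, which is indefinite.
\end{prv}

\subsection{Proof of Theorem \ref{nonrf}}\label{64}

By Lemma \ref{deligne}, the image of $c^{48}$ in $\pi_1(\wt U)=\Pi/N$ lies in every subgroup of finite index. We show that it is not trivial.

Suppose that $c^{48}\in N$. By Corollary \ref{nu}, the support of $\nu(c^{48})$ is a finite subset of $\Delta/\pm1$, invariant under the centralizer of $c^{24}$. By Proposition \ref{orbits} it is empty, so $\nu(c^{48})=0$. Now $H_1(U(0),\Z)=\Z/\deg D$, and every meridian has class $1$. The class of an element $n\in N$ is twice the sum of the coordinates of $\nu(n)$. So $c^{48}$ has class $0$. But $c$ has class $10$, and therefore $\deg D$ divides $480$.

For $(\PP^3,\mathcal O(d))$ we have $\deg D=4(d-1)^3$. This is $256$ for $d=5$ and at least $500$ for $d\ge6$. If $L$ is $9$-jet ample, some section has $9$-jet $x^9+y^9+z^9$, of Milnor number $512$. A Lefschetz pencil passing close to it has at least $512$ singular members, so $\deg D\ge512$. In no case does $\deg D$ divide $480$.

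Hence $\pi_1(\wt U)$ is not residually finite. By Corollary \ref{simpson}, neither is $\pi_1(\Sigma)$. Both groups are finitely generated, so by Malcev's theorem they are not linear.\qed

\subsection{Open questions}

The element $c^{48}$ lies in the kernel of every finite-dimensional linear representation of $\pi_1(\wt U)$. We do not know whether it has infinite order. Nor do we decide \cite[Question 2]{EM}, which asks for representations of $\pi_1(\wt U)$ that do not come from $\bar\rho$.

\begin{thebibliography}{KLMM}
\bibitem[At]{At} M. F. Atiyah, \emph{On analytic surfaces with double points}, Proc. Roy. Soc. London Ser. A 247 (1958).
\bibitem[BS]{BS} U. Bader, R. Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, arXiv:2308.06517.
\bibitem[Be]{Be} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194, Springer, 1986.
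\bibitem[Bo]{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).
\bibitem[Br]{Br} E. Brieskorn, \emph{The unfolding of exceptional singularities}, Nova Acta Leopoldina (N.F.) 52, 65--93.
\bibitem[CT]{CT} J. Carlson, D. Toledo, \emph{Discriminant complements and kernels of monodromy representations}, Duke Math. J. 97 (1999).
\bibitem[De1]{De1} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
\bibitem[De2]{De2} P. Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris 287 (1978).
\bibitem[Eb]{Eb} W. Ebeling, \emph{An arithmetic characterisation of the symmetric monodromy groups of singularities}, Invent. Math. 77 (1984).
\bibitem[EM]{EM} P. Eyssidieux, D. M\'egy, \emph{Sur l'application des p\'eriodes d'une variation de structure de Hodge attach\'ee aux familles d'hypersurfaces \`a singularit\'es simples}, arXiv:1305.3780.
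\bibitem[FO]{FO} K. Fukaya, K. Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology 38 (1999).
\bibitem[Ha]{Ha} H. Hamm, \emph{Lokale topologische Eigenschaften komplexer R\"aume}, Math. Ann. 191 (1971).
\bibitem[KLMM]{KLMM} H. Konno, J. Lin, A. Mukherjee, J. Mu\~noz-Ech\'aniz, \emph{The monodromy diffeomorphism of weighted singularities and Seiberg--Witten theory}, arXiv:2411.12202.
\bibitem[Kr]{Kr} P. Kronheimer, \emph{Some non-trivial families of symplectic structures}, preprint, 1997.
\bibitem[LMP]{LMP} F. Lalonde, D. McDuff, L. Polterovich, \emph{Topological rigidity of Hamiltonian loops and quantum homology}, Invent. Math. 135 (1999).
\bibitem[Lo]{Lo} E. Looijenga, \emph{The smoothing components of a triangle singularity II}, Math. Ann. 269 (1984).
\bibitem[Mc1]{Mc1} D. McDuff, \emph{Quantum homology of fibrations over $S^2$}, Internat. J. Math. 11 (2000).
\bibitem[Mc2]{Mc2} D. McDuff, \emph{Monodromy in Hamiltonian Floer theory}, Comment. Math. Helv. 85 (2010).
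\bibitem[MS]{MS} D. McDuff, D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.
\bibitem[Me]{Me} D. M\'egy, \emph{Sections hyperplanes \`a singularit\'es simples et exemples de variations de structure de Hodge}, arXiv:1012.2481.
\bibitem[Se1]{Se1} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).
\bibitem[Se2]{Se2} P. Seidel, \emph{Lectures on four-dimensional Dehn twists}, arXiv:math/0309012.
\bibitem[Si]{Si} C. Simpson, \emph{The construction problem in K\"ahler geometry}, in Different faces of geometry, Kluwer, 2004.
\bibitem[Sm]{Sm} G. Smirnov, \emph{Symplectic mapping class groups of K3 surfaces and Seiberg--Witten invariants}, Geom. Funct. Anal. 32 (2022).
\bibitem[STY]{STY} I. Smith, R. Thomas, S.-T. Yau, \emph{Symplectic conifold transitions}, J. Differential Geom. 62 (2002).
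\bibitem[To]{To} D. Toledo, \emph{Projective varieties with non-residually finite fundamental group}, Publ. Math. IH\'ES 77 (1993).
\bibitem[WW]{WW} H. Wang, B. Williams, \emph{On some free algebras of orthogonal modular forms}, Adv. Math. 373 (2020).
\end{thebibliography}

\end{document}
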